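\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\spann}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title{Transfer operators of finite rank for uniformly parabolic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The size of optimal local approximation spaces for parabolic problems is governed by the singular values of a transfer operator. We ask how much roughness in time can change their decay. For the transfer operator in time, which maps initial to final values, they behave like $\exp(-n^{2/d})$, up to constants in the exponent, if the diffusion coefficient is Lipschitz in time or the space dimension $d$ is one. We prove that this law collapses for $d\geq2$ just below the Lipschitz class. There are uniformly elliptic coefficients on a cube, smooth in space and with modulus of continuity $s|\log s|^{\gamma}$ in time for any $\gamma>1$, whose transfer operator has rank one. With Neumann conditions, \emph{every} solution is then exactly constant after a fixed finite time. Moreover, every sufficiently fine spectral truncation of the heat semigroup is the exact transfer operator of a coefficient close to the identity. Finite rank also occurs for scalar coefficients that take any two prescribed positive values. The classical counterexamples to backward uniqueness extinguish one chosen solution. To treat all solutions at once, we prove that the modes of frequency below $K$ can be steered simultaneously and exactly within a radius $\exp(-K^{6/5})$.
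\end{abstract}

\maketitle

\section{Introduction}

Diffusion in porous and composite materials is often modeled with coefficients that vary on many spatial scales and that switch or oscillate in time. Multiscale methods treat such problems with ansatz functions adapted to the coefficient. In the approach of Babu\v{s}ka and Lipton \cite{BL11}, these functions are the leading singular vectors of a compact transfer operator. Schleu{\ss} and Smetana \cite{SS22} extended the approach to parabolic problems whose coefficients are rough in both space and time, using oversampling in space. Together with ter Maat \cite{SSM23}, they also introduced oversampling in time, where the transfer operator maps initial values to the solution at a later time. In each setting the $(n+1)$st singular value is the smallest error achievable with $n$ local functions.

A basic question is therefore what a rough coefficient does to the singular values. An experiment in \cite{SS22} finds nearly the same values with and without fast oscillations in space and time. This suggests that the decay law for constant coefficients might hold for every uniformly elliptic coefficient. The known upper bounds support this view. For elliptic problems, the estimates of \cite{BL11,Ma26} were recently improved to the rate of the Laplacian; see \cite{HMP26} and the work of Jin cited there. Such bounds are sharp over the class of all coefficients. They do not say whether a given coefficient obeys the law from below.

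In this paper we show that, for the transfer operator in time, the law can fail as badly as possible. In every dimension $d\geq2$ we construct a coefficient with eigenvalues in $[1/2,5]$ whose transfer operator has rank one (Theorem~\ref{thm:one}). The optimal local space is then one-dimensional and has zero error. Rank zero is impossible, since positive solutions stay positive. Finite rank already occurs arbitrarily close to the heat equation and in arbitrarily short time (Theorem~\ref{thm:finite}), and for mixtures of any two distinct isotropic materials (Theorem~\ref{thm:two}). For the spatial transfer operator of \cite{SS22} in a channel, we deduce that the transverse modes can decay like a Gaussian in the oversampling distance (Corollary~\ref{cor:channel}).

These results are also a complete failure of backward uniqueness. The transfer operator is injective for coefficients that are Lipschitz in time \cite{LM60}. On $\R^d$ it suffices that the coefficient is smooth in space and has an Osgood modulus in time, such as $s|\log s|$ \cite{DP05}. Our anisotropic examples have modulus $s|\log s|^\gamma$ with any $\gamma>1$. Building on an elliptic example of Pli\'s \cite{Pl63}, Miller \cite{Mi74} constructed an equation with a nonzero solution that vanishes in finite time; see \cite{Man98,DP05,KLP25} for refinements. These constructions pass a chosen solution from one Fourier mode to the next, and the coefficient is tailored to that solution. We borrow from them the use of alternating anisotropy. To our knowledge, no uniformly parabolic equation was known whose transfer operator in time has finite rank, even with a measurable coefficient.

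Superexponential decay of all solutions as $t\to\infty$ is known for certain time-periodic parabolic systems \cite{KZ18}; see also the discussion of Floquet solutions in \cite{Ku16}. For scalar advection-diffusion equations, Rowan \cite{Ro25} obtains superexponential decay of a particular solution. He transfers it between Fourier modes and removes the residual error by a Newton iteration carried out in time. Our construction follows this pattern. Related time iterations are standard in control theory \cite{LR95,ACU21}. The new ingredient is a quantitative linear independence estimate for products of gradients of solutions (Lemma~\ref{lem:obs}). It lets us control about $K^d$ solutions at a cost whose logarithm is almost linear in $K$.

We fix the setting in Section~\ref{sec:model} and state the main results in Section~\ref{sec:main}. Section~\ref{sec:construction} builds the coefficient, Section~\ref{sec:further} treats two-phase media and oversampling in space, and Section~\ref{sec:conclusions} concludes. The longer proofs are collected in Appendix~\ref{app}.

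\section{Model problem: the linear heat equation}\label{sec:model}

Let $\Omega=(0,\pi)^d$, and let $V=H^1_0(\Omega)$ (Dirichlet case) or $V=H^1(\Omega)$ (Neumann case). Unless stated otherwise, all results hold in both cases. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2(\Omega)$ inner product and norm, and $|\cdot|$ for Euclidean and Frobenius norms. A \emph{coefficient} is a measurable field $\alpha(t,x)$ of real symmetric $d\times d$ matrices with eigenvalues in some interval $[\alpha_0,\alpha_1]\subset(0,\infty)$. We consider $u_t=\Div(\alpha\nabla u)$ in the weak form
\begin{equation}\label{eq:heat}
\langle u_t,v\rangle+(\alpha\nabla u,\nabla v)=0\qquad\text{for all }v\in V\text{ and almost every }t.
\end{equation}
Each value $u(s)\in L^2(\Omega)$ determines a unique solution in $L^2(V)\cap H^1(V^*)$, and this solution is continuous in time with values in $L^2(\Omega)$. If the right-hand side of \eqref{eq:heat} is replaced by $-(F,\nabla v)$, then
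\begin{equation}\label{eq:energy}
\|u(t)\|^2+\alpha_0\int_s^t\|\nabla u\|^2\leq\|u(s)\|^2+\alpha_0^{-1}\int_s^t\|F\|^2 .
\end{equation}

Following \cite{SSM23}, the \emph{transfer operator in time} is
\[
P_{s\to t}:L^2(\Omega)\to L^2(\Omega),\qquad u(s)\mapsto u(t).
\]
We write $P$ for the transfer operator across the whole interval on which a coefficient is defined. It is a compact contraction, and its singular value $\sigma_{n+1}$ is the Kolmogorov $n$-width of the image of the unit ball. Concatenating coefficients in time composes their transfer operators. By \eqref{eq:energy}, if coefficients with common bounds converge almost everywhere, their transfer operators converge strongly. If they converge uniformly, the operators converge in norm.

Put $g=1$ in the Dirichlet case and $g=0$ in the Neumann case, and let $\KK=\{g,g+1,\dots\}^d$. For $k\in\KK$ let $\varphi_k$ be the normalized function $\prod_j\sin(k_jx_j)$ or $\prod_j\cos(k_jx_j)$, respectively. These \emph{modes} form an orthonormal basis, and $\varphi_*:=\varphi_{(g,\dots,g)}$ is the ground state. A diagonal coefficient $q(t)$ that does not depend on $x$ multiplies $\varphi_k$ by $\exp(-\int k\cdot q(t)k\,dt)$. Let $\Pi_N$ be the orthogonal projection onto the modes with $|k|<N$, and set
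\[
H:=\overline{\spann}\{\varphi_k: k\neq0\},\qquad E_K:=\spann\{\varphi_k:0<|k|<K\}.
\]
Every transfer operator maps $H$ into $H$. In the Neumann case it also fixes the constants. Unless indicated otherwise, $c,C>0$ depend only on $d$ and may change from line to line.

\section{Optimal local approximation spaces of finite dimension}\label{sec:main}

\subsection{Motivation}\label{sec:motivation}

For $\alpha=\Id$ the singular values of $P_{0\to T}$ are the numbers $e^{-|k|^2T}$. Classical arguments, given in Appendix~\ref{app:weyl}, show that this behavior is quite robust.

\begin{proposition}[Decay law]\label{prop:weyl}
Let $\alpha$ be a coefficient on $[0,T]$ and $n\geq2$.
\begin{enumerate}
\item[(i)] We have $\sigma_n\leq\exp(-c\,\alpha_0T\,n^{2/d})$.
\item[(ii)] If $d=1$, or if $\alpha$ is Lipschitz in $t$ uniformly in $x$, then $\sigma_n\geq\exp(-Cn^{2/d})$. Here $C$ depends on $d,T,\alpha_0,\alpha_1$ and, in the second case, on the Lipschitz constant.
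\end{enumerate}
\end{proposition}

We describe informally how the lower bound can be broken. Consider the function $\varphi_k+\eps\varphi_l$, where $|l|$ is slightly larger than $|k|\approx N$ and $l$ points in another direction. A suitable anisotropic coefficient damps $\varphi_k$ faster than $\varphi_l$. After a time of order $N^{-2}\log(1/\eps)$, the solution is a multiple of $\varphi_l+\eps\varphi_k$. If errors of size $\eps$ can be created and removed exactly, we can thus replace $\varphi_k$ by a higher mode. Infinitely many such steps extinguish the solution.

Treating the modes one after another is too slow. There are about $N^d$ modes at frequency $N$, each requires a time of at least order $N^{-2}$, and the sum over dyadic $N$ diverges for $d\geq2$. We therefore move them together. This works if all of them can be steered simultaneously within a radius $\eps$ such that $\log(1/\eps)$ grows more slowly than $N^2$ by a power of $N$.

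\subsection{Transfer operators of finite rank}

For $\gamma>1$ put $\mu(s):=s\log^\gamma(e^\gamma+1/s)$. Then $\mu$ is increasing, $\mu(s)/s$ is decreasing, and $\mu(s)\geq s$. We use the regularity conditions
\begin{equation}\label{eq:reg}
|\alpha(t,x)-\alpha(s,x)|\leq\eta\,\mu(|t-s|),\qquad\sup_{t,x}|\partial_x^\nu\alpha|<\infty\ \text{ for all multi-indices }\nu .
\end{equation}
They imply H\"older continuity of every order below one.

\begin{theorem}[Finite rank near the heat equation]\label{thm:finite}
Let $d\geq2$, $T>0$, $\gamma>1$, and $0<\eta\leq1/2$. For every sufficiently large $N$ there is a coefficient on $[0,T]$ that satisfies $|\alpha-\Id|\leq\eta$ and \eqref{eq:reg}, and for which
\[
P_{0\to T}=e^{T\Delta}\,\Pi_N .
\]
\end{theorem}

\begin{theorem}[Rank one]\label{thm:one}
Let $d\geq2$, $\gamma>1$, and let $r\geq1$ be an integer. There are $T>0$ and a coefficient on $[0,T]$ with eigenvalues in $[1/2,5]$, satisfying \eqref{eq:reg} for some $\eta<\infty$, such that $P_{0\to T}$ has rank $r$. For $r=1$ there is $c_*>0$ with
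\begin{equation}\label{eq:rankone}
P_{0\to T}\,u_0=c_*\,(u_0,\varphi_*)\,\varphi_*\qquad\text{for all }u_0\in L^2(\Omega).
\end{equation}
In the Neumann case $c_*=1$, so every solution satisfies $u(T,\cdot)\equiv|\Omega|^{-1}\int_\Omega u_0$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:assembly}.

\begin{remark}
Consider Theorem~\ref{thm:one} with $r=1$. Rescaling time gives any prescribed $T$ at contrast $\alpha_1/\alpha_0=10$. Mollifying in time gives smooth coefficients with the same bounds and modulus for which $\sigma_2$ is arbitrarily small. Hence ellipticity constants and H\"older norms yield no positive lower bound for $\sigma_2$, even for smooth coefficients. Extending the coefficient periodically in time gives an equation whose only Floquet solutions are the multiples of one positive solution.
\end{remark}

\section{Construction of the coefficient}\label{sec:construction}

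\subsection{Simultaneous steering}\label{sec:steering}

Put $\eps(K):=\exp(-K^{6/5})$. The central step is the following exact controllability result.

\begin{proposition}[Steering]\label{prop:steer}
There is $K_0=K_0(d)$ with the following property. For every integer $K\geq K_0$ and every linear map $D:E_K\to H$ with $\|D\|\leq\eps(K)$, there is a coefficient on $[0,K^{-2}]$ such that
\[
P(f+Df)=e^{\Delta/K^2}f\qquad\text{for all }f\in E_K .
\]
It equals $\Id$ at both endpoints, is Lipschitz in $t$ with constant $CK^{-2}$, and satisfies $|\partial_x^\nu\alpha|\leq C_\nu$, where $C_\nu$ depends only on $d$ and $\nu$.
\end{proposition}

We do not linearize at the heat equation, but at a slightly oscillating diagonal coefficient. Let $K\geq3$ and $R\geq K^2$ be integers, and set
\[
J:=\big[\tfrac14R^{-2},\tfrac34R^{-2}\big],\qquad h:=R^{-2d-12},\qquad Y:=\{0,h,\dots,2Kh\}^d .
\]
Note that $\#Y\leq R^d$. Divide $J$ into $R^{d+3}$ intervals of length $\ell:=\frac12R^{-d-5}$ with midpoints $s_1,s_2,\dots$, and let $y^1,y^2,\dots$ run cyclically through $Y$. Fix $\psi\in C_c^\infty(-\frac12,\frac12)$ with $0\leq\psi\leq1$ and $\psi(0)=1$, and define
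\[
m(t):=\sum_i y^i\,\psi\Big(\frac{t-s_i}{\ell}\Big),\qquad\bar\alpha(t):=\Id+\diag m'(t).
\]
Then $|m'|+|m''|\leq C/R$. Moreover,
\begin{equation}\label{eq:dense}
\text{for all }y\in Y,\ t\in J\text{ there is }t'\in J\text{ with }m(t')=y\text{ and }|t-t'|\leq\tfrac12R^{-5}.
\end{equation}
Under $\bar\alpha$ the mode $\varphi_k$ evolves as $e^{-\Lambda_k(t)}\varphi_k$, where $\Lambda_k(t):=\sum_j(t+m_j(t))k_j^2$. For $|k|<R$ and $0\leq t\leq R^{-2}$ we have $0\leq\Lambda_k(t)\leq2$.

Let $\mathcal I:=\{(k,l)\in\KK^2:0<|k|<K,\ 0<|l|<R\}$ and $p\odot q:=\frac12(pq^\top+qp^\top)$. For $\xi\in\R^{\mathcal I}$ put
\[
F_\xi(t,x):=\sum_{(k,l)\in\mathcal I}\xi_{kl}\,e^{\Lambda_l(t)-\Lambda_k(t)}\,\nabla\varphi_k(x)\odot\nabla\varphi_l(x).
\]

\begin{lemma}[Observability]\label{lem:obs}
If $K$ is sufficiently large, depending only on $d$, then
\[
\int_J\int_\Omega|F_\xi|^2\,dx\,dt\geq R^{-CK}|\xi|^2\qquad\text{for all }\xi\in\R^{\mathcal I}.
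\]
\end{lemma}

The exponent is linear in $K$, although about $K^d$ solutions are involved. The reason is that the oscillation turns each spatial Fourier coefficient of $F_\xi$ into a polynomial of degree $O(K)$ in $d$ variables, sampled on a product grid. By duality, the lemma solves the linearized control problem at cost $R^{CK}$. A Newton iteration on shrinking time intervals then gives Proposition~\ref{prop:steer}. Both proofs are in Appendix~\ref{app:steer}.

\subsection{Transport of modes}\label{sec:transport}

We call the coefficient produced by the next lemma a \emph{move}.

\begin{lemma}[Move]\label{lem:move}
Let $K\geq K_0$ be an integer and $\KK_K:=\{k\in\KK:0<|k|<K\}$. Let $S'\subset S\subset\KK_K$, and let $\Phi:S'\to\KK_K\setminus S$ be injective. Let $q(t)$ be a diagonal coefficient on $[0,\tau]$, put $Q_k:=\int_0^\tau k\cdot q(t)k\,dt$, and assume
\begin{equation}\label{eq:gap}
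Q_k-Q_{\Phi(k)}\geq2K^{6/5}+1\qquad\text{for all }k\in S'.
\end{equation}
Then one can place a coefficient from Proposition~\ref{prop:steer} before $q$, and another after $q$, so that the concatenation maps $E_K$ bijectively onto itself and
\[
P\varphi_k\in(0,\infty)\,\varphi_{\Phi(k)}\quad(k\in S'),\qquad
P\varphi_k=e^{-Q_k-2|k|^2/K^2}\varphi_k\quad(k\in S\setminus S').
\]
\end{lemma}

\begin{proof}
Write $\eps=\eps(K)$ and $\tilde Q_k=Q_k+|k|^2/K^2$. Define $B$ on $E_K$ by $B\varphi_k=\varphi_{\Phi(k)}$ for $k\in S'$ and $B\varphi_k=0$ otherwise. Then $\|B\|\leq1$ and $B^2=0$. Steering with $D=-\eps B$ therefore acts on $E_K$ as $e^{\Delta/K^2}(1+\eps B)$. After this step and $q$, a mode $\varphi_k$ with $k\in S'$ has become
\[
\eps\,e^{-\tilde Q_{\Phi(k)}}\big(\varphi_{\Phi(k)}+\eps_k\varphi_k\big),\qquad
\eps_k:=\eps^{-1}e^{\tilde Q_{\Phi(k)}-\tilde Q_k}\leq\eps,
\]
by \eqref{eq:gap}. For the second steering step put $D\varphi_{\Phi(k)}=\eps_k\varphi_k$ for $k\in S'$, and $D=0$ on the other modes. Then $\|D\|\leq\eps$, and the bracket is mapped to a positive multiple of $\varphi_{\Phi(k)}$. Both maps $D$ vanish on the modes in $S\setminus S'$, which gives the second formula. Each of the three steps is a bijection of $E_K$.
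\end{proof}

With a weak anisotropy, one move raises a frequency only slightly. To cross a wide range of frequencies in a short time, we advance many thin shells in a staggered order. We fix $\kappa:=11/10$.

\begin{lemma}[Sweep]\label{lem:sweep}
Let $d\geq2$, $\gamma>1$, and $0<\eta\leq1/2$. For every sufficiently large real $N$ there is a coefficient on an interval of length $T(N)\leq C(d,\gamma)\,\eta^{-1}(\log N)^{1-\gamma}$ with these properties.
\begin{enumerate}
\item[(a)] If $|k|<N$, then $P\varphi_k=e^{-|k|^2T(N)}\varphi_k$.
\item[(b)] If $N\leq|k|<N^\kappa$, then $P\varphi_k$ is a multiple of some $\varphi_l$ with $N^\kappa\leq|l|<N^{\kappa^2}$.
\item[(c)] The coefficient consists of finitely many pieces. Each equals $\Id$ at its endpoints, has modulus $\frac\eta2\mu$ in time, and satisfies $|\alpha-\Id|\leq\eta$ and $|\partial^\nu_x\alpha|\leq C_\nu$.
\end{enumerate}
\end{lemma}

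\begin{proof}
\emph{Step 1: parameters.} Let $\zeta(x):=x_1^2/|x|^2$. Since $d\geq2$, there are levels $0<\zeta_1<\zeta_2<\zeta_3<1$ of $\zeta$ that cut $[0,\infty)^d\setminus\{0\}$ into four cones $\Gamma_1,\dots,\Gamma_4$ of equal solid angle, numbered by increasing $\zeta$. Put $\zeta_*:=\min\{\zeta_2-\zeta_1,\zeta_3-\zeta_2\}$ and
\[
K:=\lceil N^{\kappa^2}\rceil,\quad\tau:=N^{-1/5},\quad\delta:=\frac{\eta\mu(\tau)}{8},\quad\theta:=\frac{\zeta_*\delta}{20},\quad r_i:=N(1+\theta)^i .
\]
Then $\delta\to0$ as $N\to\infty$, and $\delta\geq\eta N^{-1/5}/8$. Define the shells $A_i:=\{k\in\KK:r_i\leq|k|<r_{i+1}\}$, and let $M$ be the least integer with $r_M\geq N^\kappa$. For large $N$,
\[
M\leq\theta^{-1}\log N,\qquad r_{2M}=r_M^2/N\leq(1+\theta)^2N^{1.2}<N^{1.21}=N^{\kappa^2}.
\]

\emph{Step 2: successors.} Counting lattice points in dilates of a fixed sector gives
\[
\#(A_i\cap\Gamma_j)=c_d\big((1+\theta)^d-1\big)r_i^d+O(r_i^{d-1}),
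\]
with $c_d>0$ independent of $j$. From $i$ to $i+1$ the main term grows by at least $c_d\theta^2r_i^d$. This exceeds the error terms because $\theta^2N\to\infty$. Hence there are injections $\Phi:A_i\to A_{i+1}$ that send points of $\Gamma_1,\Gamma_2,\Gamma_3,\Gamma_4$ to $\Gamma_3,\Gamma_4,\Gamma_1,\Gamma_2$, respectively.

On $[0,\tau]$ let $q^\pm(t):=\Id\pm4\delta\min\{t/\tau,1-t/\tau\}\,e_1e_1^\top$. The associated exponents are $Q_k^\pm=\tau|k|^2(1\pm\delta\zeta(k))$. For $k\in A_i$ use the sign $+$ if $k\in\Gamma_3\cup\Gamma_4$, and $-$ otherwise. Then $\pm(\zeta(k)-\zeta(\Phi(k)))\geq\zeta_*$. Also $|\Phi(k)|^2\leq(1+\theta)^4|k|^2\leq(1+5\theta)|k|^2$. Therefore
\[
Q^\pm_k-Q^\pm_{\Phi(k)}\geq\tau|k|^2(\delta\zeta_*-10\theta)\geq c\,\eta\,N^{1.6}.
\]
Since $K^{6/5}\leq CN^{1.452}$, condition \eqref{eq:gap} holds for large $N$.

\emph{Step 3: schedule.} We follow the modes with $0<|k|<N$ and the $M$ blocks of modes that start in $A_0,\dots,A_{M-1}$. In each application of Lemma~\ref{lem:move}, $S$ is the set of their current positions. There are rounds $\rho=1,\dots,2M-1$. Block $i$ advances by $\Phi$ exactly in the $M$ rounds with $M-i\leq\rho\leq2M-1-i$.

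Before such a round, block $i$ lies in $A_{2i+\rho-M}$. Block $i+1$, if it exists, has made one more step and lies in $A_{2i+\rho-M+2}$. The blocks keep their order, so the shell that block $i$ enters is empty.

A round consists of two moves. The first uses $q^+$ and advances the scheduled modes in $\Gamma_3\cup\Gamma_4$. The second uses $q^-$ and advances the remaining scheduled modes. Its targets lie in $\Gamma_3\cup\Gamma_4$ and are still free, since the first move fills only positions in $\Gamma_1\cup\Gamma_2$.

In the end block $i$ lies in $A_{i+M}$, which proves (b). Since $Q_k^++Q_k^-=2\tau|k|^2$, each round acts as the heat flow on the modes with $|k|<N$. This proves (a). The total time is
\[
(2M-1)(2\tau+4K^{-2})\leq C\,\frac{\tau\log N}{\delta}\leq C(d,\gamma)\,\eta^{-1}(\log N)^{1-\gamma}.
\]
Finally, $q^\pm$ has Lipschitz constant $\frac\eta2\mu(\tau)/\tau$ on an interval of length $\tau$, and hence modulus $\frac\eta2\mu$. The steering pieces have Lipschitz constant $CK^{-2}\leq\eta/2$. Together with $2\delta\leq\eta$, this gives (c).
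\end{proof}

\subsection{Extinction of all high modes}\label{sec:assembly}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $N_j:=N^{\kappa^j}$. By Lemma~\ref{lem:sweep},
\[
T(N_j)\leq C(d,\gamma)\,\eta^{-1}(\log N)^{1-\gamma}\kappa^{-j(\gamma-1)} .
\]
Let \emph{stage $i$} be the concatenation of the sweeps for $N_i,N_{i+1},N_{i+2},\dots$, in this order. It has finite length $\Theta_i:=\sum_{j\geq i}T(N_j)$.

By (a) and the continuity of solutions in $L^2(\Omega)$, stage $i$ multiplies $\varphi_k$ by $e^{-|k|^2\Theta_i}$ if $|k|<N_i$. Now let $N_i\leq|k|<N_{i+1}$. By (b), after the sweep for $N_j$ the solution starting from $\varphi_k$ is a bounded multiple of a mode of frequency at least $N_{j+1}$. These values tend weakly to zero. They also tend strongly to the value at the end of the stage. Hence stage $i$ annihilates $\varphi_k$.

We now run the stages in decreasing order. Put $t_i:=\sum_{j\geq i}\Theta_j$. Then $t_i\downarrow0$, and $t_0=\sum_j(j+1)T(N_j)\leq T$ for large $N$. Place stage $i$ on $[t_{i+1},t_i]$, and set $\alpha=\Id$ at all times not covered by a sweep. If $s<t$ do not lie in a common piece, then (c) gives
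\[
|\alpha(t,x)-\alpha(s,x)|\leq|\alpha(t,x)-\Id|+|\alpha(s,x)-\Id|\leq\eta\,\mu(t-s).
\]
Thus \eqref{eq:reg} holds, and $|\alpha-\Id|\leq\eta$.

Fix $k$ and let $i$ be so large that $|k|<N_i$. If $|k|<N$, then $P_{t_i\to T}\varphi_k=e^{-|k|^2(T-t_i)}\varphi_k$. If $N_j\leq|k|<N_{j+1}$, the stages $i-1,\dots,j+1$ only rescale $\varphi_k$, and stage $j$ annihilates it. Hence $P_{t_i\to T}\varphi_k=e^{(T-t_i)\Delta}\Pi_N\varphi_k$ in both cases. Since
\[
\|P_{0\to T}\varphi_k-P_{t_i\to T}\varphi_k\|\leq\|P_{0\to t_i}\varphi_k-\varphi_k\|\longrightarrow0\qquad(i\to\infty),
\]
the operators $P_{0\to T}$ and $e^{T\Delta}\Pi_N$ agree on an orthonormal basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Start with the coefficient of Theorem~\ref{thm:finite} for $T=1$ and $\eta=1/2$. Take $N$ so large that the set $S=\{k\in\KK:|k|<N\}$ of surviving modes has at least $r$ elements. We remove modes one at a time as long as $\#S>r$.

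Choose $k\in S$ with the largest maximum norm, say $|k|_\infty=k_j=:n$. Since $\#S\geq2$, we have $n>g$. Let $k'$ have the entry $n+1$ in one position other than $j$, and $g$ in all remaining positions. Then $k'\notin S$. For $q(t):=\Id+4\min\{1,t,\tau-t\}\,e_je_j^\top$ on $[0,\tau]$,
\[
\lim_{\tau\to\infty}\frac{Q_k-Q_{k'}}{\tau}\geq5n^2-(n+1)^2-4g^2\geq1 .
\]
For large $\tau$, Lemma~\ref{lem:move} with $K=\lceil N^\kappa\rceil$ therefore moves $k$ to $k'$ and rescales the other surviving modes by positive factors.

Repeat this step with $k'$ in place of $k$ until the frequency first reaches $N$. It is then at most $N+1+\sqrt d<N^\kappa$. A copy of stage $0$ now annihilates this mode and rescales the others.

After finitely many removals, $P$ is diagonal with exactly $r$ nonzero entries, all positive. The ground state is never removed, which gives \eqref{eq:rankone} for $r=1$. We have appended finitely many Lipschitz pieces and copies of stage $0$. All of them equal $\Id$ at their endpoints and have eigenvalues in $[1/2,5]$, so the stated bounds and regularity hold.
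\end{proof}

\section{Two-phase media and oversampling in space}\label{sec:further}

The experiments in \cite{SS22} include a scalar coefficient with two values whose conducting regions are switched on and off. Finite rank also occurs for two-valued scalar coefficients, if arbitrary measurable switching patterns are allowed.

\begin{theorem}[Two-phase media]\label{thm:two}
Let $d\geq2$ and $0<a_1<a_2$.
\begin{enumerate}
\item[(i)] For every $T>0$ there is a measurable $a:(0,T)\times\Omega\to\{a_1,a_2\}$ such that $P_{0\to T}$ has finite rank for $\alpha=a\,\Id$.
\item[(ii)] If $a_2/a_1$ exceeds a constant that depends only on $d$, and $T$ is sufficiently large, then $a$ can be chosen such that \eqref{eq:rankone} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
Homogenization reproduces each move up to an arbitrarily small error. The Newton iteration tolerates such errors and restores exactness. The details are in Appendix~\ref{app:further}.
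\end{proof}

Next we consider the spatial transfer operator of \cite{SS22} in a channel with insulated walls, the geometry used there for motivation. Write points of $\R\times\Omega$ as $(s,x)$, and let
\[
\Omega^{in}=(-1,1)\times\Omega,\qquad\Omega^{out}=(-L,L)\times\Omega,\qquad I=(0,T).
\]
Let $\mathcal H^{out}$ be the space of weak solutions in $L^\infty(I,L^2(\Omega^{out}))\cap L^2(I,H^1(\Omega^{out}))$ with zero initial values, homogeneous Neumann conditions on the walls, and arbitrary values at $s=\pm L$. Denote the cross-sectional mean of $u$ by $\bar u(t,s)$.

\begin{corollary}[Gaussian decay in the oversampling distance]\label{cor:channel}
Let $d\geq2$. There is a H\"older continuous, time-periodic coefficient on $\R\times\Omega$ with eigenvalues in $[1/2,5]$ such that, for all $L\geq6$, $T>0$, and $u\in\mathcal H^{out}$, we have $\bar u_t=\bar u_{ss}$ and
\[
\|\nabla(u-\bar u)\|_{L^2(I\times\Omega^{in})}\leq Ce^{-cL^2}\,\|\nabla u\|_{L^2(I\times\Omega^{out})}.
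\]
\end{corollary}

The proof is in Appendix~\ref{app:further}. Up to the error $Ce^{-cL^2}$, the local spaces thus come from a problem in one space dimension. For $\alpha=\Id$, no factor of smaller order than $e^{-L}$ is possible uniformly in $T$, as is seen from solutions that approach the steady state $\cosh(s)\cos(x_1)$.

\section{Conclusions}\label{sec:conclusions}

The singular values of the transfer operator in time obey the decay law of the heat equation if $d=1$ or if the coefficient is Lipschitz in time. For $d\geq2$, a loss of a factor $|\log s|^\gamma$ with $\gamma>1$ in the time regularity already permits every positive finite rank. Temporal roughness can therefore make the optimal local spaces finite-dimensional and exact, and can erase the entire initial state except for one number.

Our coefficients are specially designed, and we make no claim about typical ones. We have not treated all moduli that violate the Osgood condition, and Corollary~\ref{cor:channel} does not determine the decay of the spatial singular values at fixed $L$. Rowan \cite{Ro25} asks whether an incompressible flow can make all mean-zero solutions decay superexponentially. Our argument changes the diffusion tensor and does not answer that question.

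\appendix
\section{Proofs}\label{app}

\subsection{Proofs of Section~\ref{sec:motivation}}\label{app:weyl}

\begin{proof}[Proof of Proposition~\ref{prop:weyl} (Decay law)]
Let $\lambda_1\leq\lambda_2\leq\cdots$ be the numbers $|k|^2$, $k\in\KK$. For $n\geq2$, both $\lambda_n$ and $\frac1n\sum_{i\leq n}\lambda_i$ are comparable to $n^{2/d}$.

(i) We use the volume argument of \cite[Chapter V]{Te97}. Let $\mathcal G(t)$ be the Gram determinant of the solutions that start from the first $n$ right singular vectors. We may assume $\sigma_n>0$, so that $\mathcal G>0$ on $[0,T]$. If $v_1,\dots,v_n$ is an orthonormal basis of the span of these solutions at time $t$, then
\[
(\log\mathcal G)'=-2\sum_{i\leq n}(\alpha\nabla v_i,\nabla v_i)\leq-2\alpha_0\sum_{i\leq n}\lambda_i
\]
for almost every $t$. Hence $\sigma_n^{2n}\leq\mathcal G(T)\leq\exp(-2\alpha_0T\sum_{i\leq n}\lambda_i)$.

(ii) Suppose that $\alpha$ has Lipschitz constant $C_L$ in time. We use the Dirichlet quotient $(\alpha\nabla u,\nabla u)/\|u\|^2$, as in \cite{BT73}. Freeze $\alpha$ on time steps of length $\tau$. Within a step the quotient does not increase, by the spectral theorem. Between steps it grows by a factor of at most $1+C_L\tau/\alpha_0$. For initial values in the span of the first $n$ modes, it therefore stays below $\alpha_1\lambda_ne^{C_LT/\alpha_0}$. The quotient equals $-(\log\|u\|)'$, so $\|u(T)\|\geq e^{-C\lambda_n}\|u(0)\|$. Let $\tau\to0$ and apply the max-min principle.

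Now let $d=1$. We use the determinant of Karlin and McGregor \cite{KM59}. Split $\Omega$ into consecutive intervals $I_1,\dots,I_n$ of length $\ell=\pi/n$, with $n$ so large that $\ell^2\leq T$. Let $f_i$ be the normalized indicator function of the middle half of $I_i$. We claim that
\begin{equation}\label{eq:det}
\det\big[(Pf_i,f_j)\big]_{i,j}\geq e^{-Cn^3}.
\end{equation}
By approximation we may assume that $\alpha$ is smooth.

The function $W(t,x):=\det[(P_{0\to t}f_i)(x_j)]$ solves $W_t=\sum_j\partial_j(\alpha(t,x_j)\partial_jW)$ in $\{0<x_1<\dots<x_n<\pi\}$. It vanishes where two coordinates agree, satisfies the given boundary condition on the other faces, and has initial value $\prod_if_i(x_i)$. The maximum principle gives first $W\geq0$, and then $W\geq\prod_iw_i(t,x_i)$ on $I_1\times\dots\times I_n$. Here $w_i$ solves the Dirichlet problem on $I_i$ with initial value $f_i$.

On compact subsets of the unit interval and for time differences in $[\frac12,1]$, the Dirichlet Green function has a positive lower bound that depends only on the subset and on $\alpha_0,\alpha_1$ \cite{Ar68}. Rescaling and iterating over $\lceil T/\ell^2\rceil$ equal time steps gives $w_i(T)\geq e^{-Cn^2}f_i$. The left-hand side of \eqref{eq:det} equals $\int W(T,x)\prod_jf_j(x_j)\,dx$, so the claim follows.

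Thus $\sigma_1\cdots\sigma_n\geq e^{-Cn^3}$. Using this with $2n$ in place of $n$, together with $\sigma_i\leq1$, we get $\sigma_n^{\,n}\geq\sigma_1\cdots\sigma_{2n}\geq e^{-8Cn^3}$. Small $n$ are covered by monotonicity.
\end{proof}

\subsection{Proofs of Section~\ref{sec:steering}}\label{app:steer}

\begin{proof}[Proof of Lemma~\ref{lem:obs} (Observability)]
Let $|\xi|=1$ and $X:=\max_{J\times\overline\Omega}|F_\xi|+e^{-R}$. Define
\[
G(t,y,x):=\sum_{(k,l)\in\mathcal I}\xi_{kl}\exp\Big(\sum_j(t+y_j)(l_j^2-k_j^2)\Big)\nabla\varphi_k(x)\odot\nabla\varphi_l(x),
\]
so that $F_\xi(t,x)=G(t,m(t),x)$.

\emph{Step 1: from the curve to the grid.} Fix $y\in Y$ and $x\in\overline\Omega$, and let $f(t)$ be an entry of $G(t,y,x)$. It is a sum of exponentials in $t$. The exponents have modulus at most $R^2$, and the moduli of the coefficients sum to at most $R^C$. For large $K$, its Taylor polynomial $\tilde f$ of degree $R$ at $0$ therefore satisfies
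\[
|f-\tilde f|\leq\frac{eR^C}{(R+1)!}\leq e^{-R}\qquad\text{on }J.
\]
In particular, $|\tilde f(t')|\leq X$ for all $t'\in J$ with $m(t')=y$. Markov's inequality gives $\max_J|\tilde f'|\leq2R^2|J|^{-1}\max_J|\tilde f|=4R^4\max_J|\tilde f|$. By \eqref{eq:dense},
\[
\max_J|\tilde f|\leq X+\tfrac2R\max_J|\tilde f|,
\]
and hence $\max_J|f|\leq3X$. Each entry of $G$ is $2\pi$-periodic and either even or odd in each $x_j$. Fixing $t_*\in J$, we obtain
\begin{equation}\label{eq:grid}
|G(t_*,y,x)|\leq CX\qquad\text{for all }y\in Y,\ x\in\R^d.
\end{equation}

\emph{Step 2: interpolation.} For $p\in\Z^d$ put $[p]:=(|p_1|,\dots,|p_d|)$. Then $\varphi_k=\sum_{[p]=k}z_pe^{ip\cdot x}$ with $c\leq|z_p|\leq C$. Let $n\in\Z^d$ have nonnegative entries and $|n|\leq2R$. The $n$th Fourier coefficient of $G(t_*,y,\cdot)$ is
\begin{equation}\label{eq:fourier}
-\exp\Big(\sum_jy_jn_j^2\Big)\sum_{|p|<K}B_p\prod_jw_j^{\,p_j},\qquad w_j:=e^{-2n_jy_j},
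\end{equation}
where
\[
B_p:=\xi_{[p],[n-p]}\,z_p\,z_{n-p}\,e^{t_*(|n-p|^2-|p|^2)}\,p\odot(n-p)
\]
if $([p],[n-p])\in\mathcal I$, and $B_p:=0$ otherwise. Since $\frac12|p|^2|q|^2\leq|p\odot q|^2\leq|p|^2|q|^2$, we have, whenever $([p],[n-p])\in\mathcal I$,
\begin{equation}\label{eq:Bp}
c\,|\xi_{[p],[n-p]}|\leq|B_p|\leq CR^2\,|\xi_{[p],[n-p]}|.
\end{equation}

Let $\supp n:=\{j:n_j\neq0\}$. For $j\notin\supp n$ we have $w_j=1$. For $j\in\supp n$, the variable $w_j$ takes $2K+1$ values in $[\frac12,1]$ as $y$ runs through $Y$, and their mutual distances are at least $h$. The Lagrange basis polynomials for these nodes have coefficients bounded by $(2/h)^{2K}\leq R^{CK}$.

By \eqref{eq:grid}, the sum over $p$ in \eqref{eq:fourier} is bounded by $CX$ for all $y\in Y$. Multiply it by $\prod_jw_j^K$ and interpolate in each variable $w_j$ with $j\in\supp n$. This bounds its coefficients:
\begin{equation}\label{eq:coeff}
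\Big|\sum_{p:\ p_j=k_j\ (j\in\supp n)}B_p\Big|\leq R^{CK}X\qquad\text{for every }k\in\Z^d.
\end{equation}

Given $(k,l)\in\mathcal I$, take $n=k+l$. The term $p=k$ in \eqref{eq:coeff} has norm at least $c|\xi_{kl}|$. If $n$ has full support, it is the only term; this always holds in the Dirichlet case. Any other term has $p_j\neq0$ for some $j\notin\supp n$, so the support of $[p]+[n-p]$ strictly contains that of $n$. There are at most $R^d$ such terms. By \eqref{eq:Bp} and downward induction on $\#\supp(k+l)$, which takes at most $d$ steps, we get $|\xi_{kl}|\leq R^{CK}X$ for all $(k,l)\in\mathcal I$.

\emph{Step 3: conclusion.} As $|\xi|=1$ and $\#\mathcal I\leq R^{2d}$, it follows that $X\geq R^{-CK}$. Since $K\leq\sqrt R$, the term $e^{-R}$ is at most half of this bound for large $K$. Hence $\max_{J\times\overline\Omega}|F_\xi|\geq\frac12R^{-CK}$. The function $F_\xi$ is Lipschitz on $J\times\overline\Omega$ with constant $R^C$. After enlarging $C$, we conclude that $|F_\xi|\geq R^{-CK}$ on a subset of measure at least $R^{-CK}$. This proves the lemma.
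\end{proof}

\begin{lemma}[One Newton step]\label{lem:newton}
There is $C_1=C_1(d)$ such that the following holds for sufficiently large integers $K$ and all integers $R\geq K^2$. Let $D:E_K\to H$ be linear with $\|D\|\leq\eps\leq R^{-2C_1K}$. Then there are a smooth coefficient $\alpha=\bar\alpha+b$ on $[0,1/R]$, equal to $\Id$ near both endpoints, and a linear map $D':E_K\to H$ such that
\begin{gather}
P(f+Df)=(1+D')e^{\Delta/R}f\quad(f\in E_K),\qquad\|D'\|\leq R^{C_1K}\eps\,(\eps+e^{-R}),\label{eq:newton}\\
|\partial_x^\nu b|+|\partial_t\partial_x^\nu b|\leq(2R)^{|\nu|}R^{C_1K}\eps\quad\text{for all }\nu.\label{eq:bbound}
\end{gather}
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(0,R^{-2})$ with $0\leq\chi\leq1$, $\chi=1$ on $J$, and $|\chi'|\leq CR^2$. By Lemma~\ref{lem:obs}, the form $(\xi,\xi')\mapsto\iint\chi\,F_\xi:F_{\xi'}$ is coercive with constant $R^{-CK}$. Hence there is $\xi$ with $|\xi|\leq R^{CK}\eps$ such that the symmetric field $b:=\chi F_\xi$ satisfies
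\begin{equation}\label{eq:moments}
\int_0^{R^{-2}}e^{\Lambda_l-\Lambda_k}\,(b\nabla\varphi_k,\nabla\varphi_l)\,dt=(D\varphi_k,\varphi_l)\qquad\text{for all }(k,l)\in\mathcal I.
\end{equation}
The spatial frequencies of $b$ are at most $2R$, so \eqref{eq:bbound} holds with some constant $C$ in place of $C_1$. In particular, $\beta:=\sup|b|\leq R^{CK}\eps$. If $C_1$ and $K$ are large, then $\alpha$ has eigenvalues in $[\frac12,\frac32]$.

Let $f=\sum f_k\varphi_k\in E_K$ with $\|f\|=1$, and let $u$ solve \eqref{eq:heat} with $u(0)=f+Df$. Write $u=v+w+z$, where $v=\sum f_ke^{-\Lambda_k}\varphi_k$ and, in the weak sense,
\begin{align*}
w_t-\Div(\bar\alpha\nabla w)&=\Div(b\nabla v),& w(0)&=Df,\\
z_t-\Div(\alpha\nabla z)&=\Div(b\nabla w),& z(0)&=0.
\end{align*}
Both $w$ and $z$ take values in $H$. Applying \eqref{eq:energy} to $v$, $w$, and $z$ in turn gives
\[
\sup_t\|w\|+\|\nabla w\|_{L^2(L^2)}\leq C(\eps+\beta),\qquad\sup_t\|z\|\leq C\beta(\eps+\beta).
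\]
For $0<|l|<R$, testing the equation for $w$ with $\varphi_l$ yields
\[
\frac{d}{dt}\big(e^{\Lambda_l}(w,\varphi_l)\big)=-\sum_kf_k\,e^{\Lambda_l-\Lambda_k}(b\nabla\varphi_k,\nabla\varphi_l).
\]
By \eqref{eq:moments}, $w(R^{-2})$ is orthogonal to all these modes. On $[R^{-2},1/R]$ we have $\bar\alpha=\Id$ and $b=0$, so $\|w(1/R)\|\leq Ce^{-R}(\eps+\beta)$. Also $v(1/R)=e^{\Delta/R}f$, and this function has norm at least $e^{-1}$ because $K^2\leq R$. Define $D'$ by $D'e^{\Delta/R}f:=w(1/R)+z(1/R)$. It is linear, since $b$ does not depend on $f$, and it satisfies \eqref{eq:newton} for sufficiently large $C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer} (Steering)]
Put $R_i:=2^{i+1}K^2$ and $\eps_i:=\exp(-(3/2)^iK^{6/5})$ for $i\geq0$. Then $\sum_i1/R_i=K^{-2}$ and $e^{-R_i}\leq\eps_i$. If $K_0$ is large, then for all $K\geq K_0$ and $i\geq0$,
\begin{equation}\label{eq:slack}
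R_i^{C_1K}\leq\eps_i^{-1/4},\qquad3\eps_i^{7/4}\leq\eps_i^{3/2}=\eps_{i+1}.
\end{equation}
Start with $D_0=D$. Given $D_i$ with $\|D_i\|\leq\eps_i$, apply Lemma~\ref{lem:newton} with $R=R_i$ and $\eps=\eps_i$ on the next time interval, and put $D_{i+1}:=D'$. Then $\|D_{i+1}\|\leq2\eps_i^{7/4}\leq\eps_{i+1}$.

At time $\tau_i:=\sum_{j<i}1/R_j$, the solution with initial value $f+Df$ equals $(1+D_i)e^{\tau_i\Delta}f$. Letting $i\to\infty$ and using continuity in $L^2(\Omega)$ gives $P(f+Df)=e^{\Delta/K^2}f$.

On the $i$th interval the right-hand side of \eqref{eq:bbound} is at most $(2R_i)^{|\nu|}\eps_i^{3/4}\leq C_\nu/R_i$, uniformly in $i$ and $K$. Moreover $|m'|+|m''|\leq C/R_i$, and the coefficient equals $\Id$ near each $\tau_i$. Setting $\alpha=\Id$ at time $K^{-2}$, we obtain the stated regularity.
\end{proof}

\subsection{Proofs of Section~\ref{sec:further}}\label{app:further}

\begin{proof}[Proof of Theorem~\ref{thm:two} (Two-phase media)]
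We use the characterization of two-phase composites due to Murat and Tartar and to Lurie and Cherkaev; see \cite[Theorems 2.1.2 and 2.2.13]{Al02}. Let $\lambda^-<\lambda^+$ be the harmonic and arithmetic means of $a_1$ and $a_2$. Let $\mathcal M$ be the set of symmetric matrices whose eigenvalues $\lambda_i$ lie in $[\lambda^-,\lambda^+]$ and satisfy
\[
\sum_i\frac1{\lambda_i-a_1}\leq\frac1{\lambda^--a_1}+\frac{d-1}{\lambda^+-a_1},\qquad
\sum_i\frac1{a_2-\lambda_i}\leq\frac1{a_2-\lambda^-}+\frac{d-1}{a_2-\lambda^+}.
\]
Then every measurable $\mathcal M$-valued field on $\Omega$ is an $H$-limit of scalar fields with values in $\{a_1,a_2\}$.

\emph{Step 1: normalization.} Multiplying $a_1$ and $a_2$ by a common factor only rescales time. Let $\lambda:=(\lambda^-+(d-1)\lambda^+)/d$. By strict convexity and $d\geq2$, the matrix $\lambda\,\Id$ satisfies all the inequalities strictly. For (i) we normalize $\lambda=1$ and choose $\eta$ so that $\mathcal M$ contains all symmetric matrices within distance $\eta$ of $\Id$.

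For (ii) we normalize $a_1a_2=1$ and consider eigenvalues in $[1/2,5]$. As $a_2\to\infty$, we have $\lambda^-\to0$ and $\lambda^+\to\infty$. In the first inequality the left side stays bounded and the right side tends to infinity. The two sides of the second are $(d+o(1))/a_2$ and $(2d-1+o(1))/a_2$. So $\mathcal M$ contains all these matrices if $a_2/a_1$ is large. In both cases, the coefficients we need take values in $\mathcal M$.

\emph{Step 2: approximation.} The transfer operator of a continuous $\mathcal M$-valued coefficient is a strong limit of transfer operators of two-phase coefficients. Indeed, by \eqref{eq:energy} we may first make the coefficient piecewise constant in time. On each time step, $H$-convergence implies strong convergence of the resolvents in $L^2(\Omega)$, for either boundary condition. The semigroups then converge strongly by the Trotter--Kato theorem.

\emph{Step 3: exact steering.} In the proof of Proposition~\ref{prop:steer}, replace the coefficient of the $i$th step by a two-phase approximation before defining $D_{i+1}$. The space $(1+D_i)E_K$ is finite-dimensional, so by Step~2 we can arrange that $D_{i+1}$ changes by at most $\eps_i^{7/4}$. By \eqref{eq:slack}, the induction is unaffected. Hence, for large $K$, the identity $P(f+Df)=e^{\Delta/K^2}f$ can be achieved with a two-phase coefficient.

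\emph{Step 4: exact moves.} Consider one of the moves in Section~\ref{sec:construction}. It is continuous, and its transfer operator restricts to a bijection $U$ of $E_K$. By Step~2 there is a two-phase transfer operator $\tilde P$ such that $D:=\tilde PU^{-1}-1:E_K\to H$ has norm at most $\eps(K)$. Follow it by the steering of Step~3. The result acts on $E_K$ exactly as $e^{\Delta/K^2}U$.

Thus each move has a two-phase version that is longer by $K^{-2}$ and acts on $E_K$ as the original move followed by the heat flow. Parts (a) and (b) of Lemma~\ref{lem:sweep} and the bound on $T(N)$ remain valid. The arguments of Section~\ref{sec:assembly} then give $P_{0\to t_0}=e^{t_0\Delta}\Pi_N$ with $t_0$ arbitrarily small. In case (ii) they also give \eqref{eq:rankone} after a finite time. On the remaining time interval we set $a=a_1$, which preserves both conclusions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:channel} (Gaussian decay)]
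Take the Neumann coefficient of Theorem~\ref{thm:one} with $r=1$ and $\gamma=2$, and let $T_0$ be its duration. It equals $\Id$ at both endpoints. Let $\alpha^\perp$ be its $T_0$-periodic extension, with transfer operators $P^\perp$. In the channel we use the block diagonal coefficient $\diag(1,\alpha^\perp(t,x))$.

Testing with functions of $(t,s)$ shows that $\bar u_t=\bar u_{ss}$. Hence $v:=u-\bar u$ belongs to $\mathcal H^{out}$ and has zero cross-sectional mean. Let $\chi\in C_c^\infty(-L,L)$ equal one for $|s|\leq L-1$, with $|\chi'|+|\chi''|\leq C$. Then $\chi v$ solves the equation in $\R\times\Omega$ with zero initial values and source $\chi''v-2\partial_s(\chi'v)$. By Duhamel's formula,
\[
\chi v(t)=\int_0^t\big(e^{(t-t')\partial_s^2}\otimes P^\perp_{t'\to t}\big)\big[\chi''v-2\partial_s(\chi'v)\big](t')\,dt'.
\]
If $t-t'\geq2T_0$, then $[t',t]$ contains an interval $[jT_0,(j+1)T_0]$, and the integrand vanishes. If $t-t'<2T_0$, the one-dimensional heat kernel and its spatial derivative are bounded by $Ce^{-cL^2}$ at distances of at least $L-3$. Young's inequality in time therefore gives
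\[
\|v\|_{L^2(I\times(-2,2)\times\Omega)}\leq Ce^{-cL^2}\|v\|_{L^2(I\times\Omega^{out})}.
\]
The parabolic Caccioppoli inequality of \cite[Appendix A.2]{SS22} bounds $\|\nabla v\|_{L^2(I\times\Omega^{in})}$ by $C$ times the left-hand side, with $C$ independent of $T$. The Poincar\'e inequality on each cross-section bounds $\|v\|_{L^2(I\times\Omega^{out})}$ by $\|\nabla u\|_{L^2(I\times\Omega^{out})}$.
\end{proof}

\end{document}
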